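\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumitem}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RS}{\hat{\mathbb C}}
\newcommand{\Hq}{\mathbf H}
\newcommand{\UH}{\mathbb H}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\title{Regularity and rigidity of rotation curves of bounded type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Jordan curve on which a holomorphic map acts as a homeomorphism with bounded type rotation number is a quasicircle, and that the map is quasisymmetrically conjugate to the rotation. The curve is not assumed to have any regularity or to bound a rotation domain, and it may contain any number of critical points. As a consequence, the quasicircle hypothesis can be removed from Lim's theorems on $C^{1+\alpha}$ rigidity, on the absence of invariant line fields, and on the combinatorial rigidity of Herman curves.
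\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Rotation curves}

A holomorphic map can act as an irrational rotation on a Siegel disk or a Herman ring. It can also do so on a single invariant curve, with no rotation domain on either side.

\begin{definition}
A \emph{holomorphic curve map} is an orientation-preserving homeomorphism $f:\Hq\to\Hq$ of a Jordan curve in $\RS$ that extends holomorphically to a neighborhood of $\Hq$. It is \emph{of bounded type} if its rotation number is irrational and has bounded continued fraction entries.
\end{definition}

Following \cite{Lim}, we call $\Hq$ a \emph{rotation curve} if $f|_\Hq$ is conjugate to an irrational rotation, and a \emph{Herman curve} if moreover $\Hq$ does not lie in the closure of a rotation domain. The rigidity theory of \cite{Lim}, and the renormalization theory built on it in \cite{Lim24}, assume that $\Hq$ is a quasicircle. We show that this assumption is automatically satisfied.

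\begin{thmx}[Regularity]\label{thm:main}
Let $f:\Hq\to\Hq$ be a holomorphic curve map of bounded type. Then $\Hq$ is a quasicircle, and $f|_\Hq$ is quasisymmetrically conjugate to a rigid rotation.
\end{thmx}

In particular, $f$ has no wandering arcs on $\Hq$, and $\Hq$ has Hausdorff dimension less than two.

For a round circle, Theorem \ref{thm:main} is classical. It is due to Herman \cite{H79} for diffeomorphisms, and to Herman and \'Swi\c{a}tek in the presence of critical points. Petersen \cite{Pe04} extended the latter result to curves that are already known to be quasicircles. Zhang \cite{Z11} proved that bounded type Siegel disks of rational maps are quasidisks. Lim \cite{Lim23} obtained uniform bounds for Herman rings of the simplest configuration, and used them to construct Herman quasicircles. Uniform bounds for neutral polynomials appear in \cite{DL22,DLZ26}. These constructions of quasicircles all start from a rotation domain. To our knowledge, no regularity was known for a general Herman curve of bounded type.

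The arithmetic condition is optimal. If $\Hq$ contains a critical point, the conclusion of Theorem \ref{thm:main} forces bounded type \cite{Pe04}. It follows that for unbounded type, the Jordan boundaries of the quadratic Siegel disks in \cite{PZ04} are not quasicircles. We do not treat invariant continua other than Jordan curves, and our bounds depend on $f$.

\subsection{Rigidity}

Near a point $c\in\Hq$, the preimage of $\Hq$ cuts the sphere into sectors. The \emph{inner criticality} $d_0(c)$ is the number of sectors that lie inside $\Hq$ and are mapped inside $\Hq$. The \emph{outer criticality} $d_\infty(c)$ is defined in the same way using the outside. The local degree at $c$ is $d_0(c)+d_\infty(c)-1$. A map $h$ is \emph{uniformly $C^{1+\alpha}$-conformal} on $\Hq$ if
\[
h(z+w)=h(z)+h'(z)w+O(|w|^{1+\alpha})
\]
uniformly for $z\in\Hq$ and small $w\in\C$.

\begin{thmx}[$C^{1+\alpha}$ rigidity on Jordan curves]\label{thm:rigidity}
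Let $f_1:\Hq_1\to\Hq_1$ and $f_2:\Hq_2\to\Hq_2$ be holomorphic curve maps with the same bounded type rotation number. Suppose each curve contains exactly one critical point, with criticalities $(d_0,d_\infty)$. Then $f_1$ and $f_2$ are quasiconformally conjugate near their curves, by a map that is uniformly $C^{1+\alpha}$-conformal on $\Hq_1$ for some $\alpha>0$. The curves are $C^1$ if $d_0=d_\infty$. Otherwise they have the same Hausdorff dimension, which lies in $(1,2)$.
\end{thmx}

For circles this is the theorem of de Faria and de Melo \cite{dFdM}, and for quasicircles it is due to Lim \cite{Lim}. The results of \cite{Lim} on rational maps extend in the same way. Here a rotation curve of a rational map means a rotation curve of one of its iterates.

\begin{thmx}[Rational maps]\label{thm:rational}
\leavevmode
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item Let $f$ be a rational map of degree at least two that has rotation curves, all of bounded type. Suppose each critical point in the Julia set $J(f)$ is preperiodic or eventually lands on a rotation curve. Then $J(f)$ carries no invariant line field. If $f$ has no Herman curve, then $J(f)$ has zero area.
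\item Fix $d_0,d_\infty\ge2$ and a bounded type number $\theta$. Consider rational maps of degree $d_0+d_\infty-1$ whose only non-repelling periodic points are fixed points $0$ and $\infty$ of local degrees $d_0$ and $d_\infty$. Assume that all other critical points lie on an invariant Herman curve of rotation number $\theta$ separating $0$ from $\infty$. Such a map is determined up to conformal conjugacy by the criticalities of these points and their relative positions in the linearizing coordinate. It is a limit of maps with degenerating Herman rings.
\end{enumerate}
\end{thmx}

\subsection{Outline}

We measure the failure of $\Hq$ to be a quasicircle at the combinatorial scale $r$ by two extremal widths. The first, $N(r)$, concerns paths that join points at combinatorial distance at least $r$ within one side of $\Hq$. The second, $X(r)$, allows the paths to cross $\Hq$. Our aim is to show that both are $O(1/r)$.

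Section \ref{sec:chords} gives the elementary bound $N(r)=O(r^{-2})$. This just fails to control $X(r)$, because a path may travel far by very many small jumps. Section \ref{sec:covering} uses the hyperbolic area of a punctured sphere to show that most paths in a wide family stay short under iteration. In Section \ref{sec:many}, we obtain a power saving for paths with many jumps, which gives a polynomial bound for $X(r)$. In Section \ref{sec:bounds}, we improve this to $O(1/r)$ and then localize it. The theorems are deduced in Section \ref{sec:proofs}.

The use of extremal widths follows the near-degenerate approach of Kahn and Lyubich. The balance between the number of sheets and the number of parallel strands in Section \ref{sec:covering} is the idea behind their Quasi-Additivity Law and Covering Lemma \cite{KL09}. We prove the version we need directly, since $f$ is only locally holomorphic and the degrees are unbounded. The strategy of showing that a degeneration would have to grow too quickly comes from \cite{DL22,Lim23}.

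\subsection{Notation}

Fix a holomorphic curve map $f:\Hq\to\Hq$ of bounded type. Constants $C,c>0$ and implicit constants depend only on $f$.

Let $\phi:\Hq\to\R/\Z$ be the Poincar\'e semiconjugacy to the rotation, and let $\mu$ be the invariant probability measure. The \emph{combinatorial length} of an arc $I\subset\Hq$ is $|I|=\mu(I)$. Combinatorial distances are measured after applying $\phi$. By bounded type,
\begin{equation}\label{eq:bt}
\text{any $n$ consecutive points of an orbit are $c/n$-separated and $C/n$-dense.}
\end{equation}
We write $I_{-j}=(f|_\Hq)^{-j}(I)$.

The \emph{width} of a path family is the infimum of the area $\|\rho\|^2$ over \emph{admissible} conformal metrics $\rho$, that is, those giving each path length at least one. Width is countably subadditive and does not increase under holomorphic maps. We ignore nonrectifiable paths and paths through a given finite set, as they have zero width. We often use the \emph{series law}: if each path of a family contains $n$ non-overlapping subpaths from a family of width $W$, then the first family has width at most $W/n^2$.

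A family of paths in the closed upper half-plane is \emph{localized} if there is a disk, of some radius $y$, in which each member has a subpath of diameter at least $cy$. Such a family has width $O(1)$.

\section{Chords and their traces}\label{sec:chords}

\subsection{A topological extension}

We may assume that $\Hq$ separates $0$ from $\infty$. The components of $\RS\setminus\Hq$ are its \emph{sides}, and $0,\infty$ are their \emph{poles}. A point of $\Hq$ is \emph{$Y$-critical} if its criticality on the side $Y$ is at least two.

\begin{lemma}\label{lem:model}
The restriction of $f$ to some neighborhood of $\Hq$ extends to a topological branched covering of $\RS$ that fixes both poles and has no other critical points off $\Hq$. For each side $Y$, a single component $\Theta\subset Y$ of $f^{-1}(Y)$ is adjacent to all non-critical points of $\Hq$. It is a disk containing the pole, and $f:\Theta\to Y$ is branched at most at the pole.
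\end{lemma}

\begin{proof}
At each critical point $c$, attach $d_\infty(c)-1$ small loops outside $\Hq$ and $d_0(c)-1$ small loops inside, bounding disjoint disks. Define a map $R$ to be $f$ on $\Hq$. Let it send each loop homeomorphically onto $\Hq$, and the enclosed disk onto the side opposite to the one containing that disk. Extend $R$ over the two remaining faces by topological power maps centered at the poles.

The maps $R$ and $f$ have the same arrangement of sectors at each point of $\Hq$. Hence the identity of $\Hq$ extends to a homeomorphism $\iota$ between neighborhoods of $\Hq$ with $R\circ\iota=f$. After shrinking the neighborhood, the Schoenflies theorem extends $\iota$ to a homeomorphism of $\RS$ fixing the poles. Take $R\circ\iota$.
\end{proof}

We denote this extension by $f$. Away from $\Hq$, it is used only for topological arguments.

For each side $Y$, let $p:\UH\to Y\setminus\{\text{pole}\}$ be a holomorphic universal covering with deck group $\Z$. It extends to a covering $\R\to\Hq$. The \emph{height} of $p(\zeta)$ is $\im\zeta$. The \emph{harmonic length} $\omega(I)$ of an arc is the Euclidean length of its lift to $\R$.

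Let $A'\subset A$ be the annular neighborhoods of $\Hq$ consisting of points of height less than $h$ and $2h$ respectively. Choose $h$ so small that $f$ is holomorphic near $\overline A$, and both $A$ and $f(A)$ have height less than one.

Fix a side $Y$. Let $M\subset\Hq$ be an arc such that $M,\dots,f^{j-1}(M)$ have no critical points in their interiors, and fix a lift of $f^j(M)$ to $\R$. There is a unique continuous map $G:\overline\UH\to\overline Y$ with $f^j\circ G=p$ that sends this lift to $M$. We call it the \emph{branch of $f^{-j}$ along $M$}. For $j=1$, it lifts to a homeomorphism $\UH\to p^{-1}(\Theta)$ preserving the end $i\infty$.

Whenever we pull a path family back by a branch, we keep only those paths whose intermediate preimages stay in $A$. The branch is holomorphic along them, so pulling back does not increase width.

\begin{lemma}\label{lem:branches}
Let $M,M'$ be disjoint arcs as above, contained in a proper arc $I\subset\Hq$. Lift their $j$th images into one lift of $f^j(I)$. Let $J\subset I$ be the closed arc between them. If $J,\dots,f^{j-1}(J)$ contain no $Y$-critical point, the branches along $M$ and $M'$ coincide. Otherwise they differ at every point of $\UH$. The same holds if $M$ and $M'$ share only an endpoint.
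\end{lemma}

\begin{proof}
Take $j=1$ and follow the branch along $M$ over the lift of $f(I)$. Its values stay on $\Hq$ until they reach a $Y$-critical point. There they turn onto a loop, and they cannot return to $\Hq$ in less than a full period. Two lifts under a covering either coincide or differ everywhere. The general case follows by induction.
\end{proof}

\subsection{Chords}

A \emph{chord} is a path in $\C^*$ whose endpoints lie on $\Hq$ and whose other points lie in one side. Lift it to $\overline\UH$. Its \emph{shadow} is the real interval between its endpoints, and its \emph{size} is the combinatorial length of the shadow, counted with multiplicity. A chord \emph{covers} an arc $M$ if its shadow contains a lift of $M$.

Fix $\varepsilon>0$ smaller than $\dist(\Hq,\partial A')$ and $\dist(A',\partial A)$, and so small that chords of Euclidean length less than $\varepsilon$ have size less than $1/2$.

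\begin{lemma}[Traces]\label{lem:trace}
Let $M$ be an arc with no critical point in its interior, and let $G$ be the branch of $f^{-1}$ along $M$. If a chord $\gamma$ covers $M$, there is a lifted chord $\gamma'$ covering the chosen lift of $f(M)$ such that $G(\gamma')$ is a subpath of $\gamma$.
\end{lemma}

We call $\gamma'$ a \emph{trace} of $\gamma$ along $M$.

\begin{proof}
Lift $G$ and $\gamma$ to $\overline\UH$. Let $\beta$ be the vertical ray over an interior point of $f(M)$. Then $G(\beta)$ joins $M$ to $i\infty$, so its intersection number with $\gamma$ is odd. The maximal subpaths of $\gamma$ in $G(\UH)$ pull back under $G$ to chords. Finitely many of these meet $\beta$, and one has odd intersection number with it. Its endpoints are not interior to $f(M)$, since $\gamma$ does not touch the interior of $M$. Hence it covers $f(M)$.
\end{proof}

\begin{lemma}\label{lem:harmonic}
Let $M\subset\Hq$ be a proper arc.
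\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item We have $\omega(f(M))\le C\omega(M)$.
\item The lifted chords of height at most one that cover a given lift of $M$ have width $O(\log(2/\omega(M)))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the function equal to the height of $f$ on $\Theta\cap A$ and to zero elsewhere in $Y\cap A$. It is bounded and subharmonic, and it vanishes on $\Hq$. By the maximum principle, it is at most $C$ times the height. Away from the critical points, the induced map of $\R/\Z$ is analytic by reflection, and its derivative is therefore at most $C$. This proves (1).

For (2), let $x$ be the midpoint of the lift. A bounded multiple of the metric $|d\zeta|/(|\zeta-x|+\omega(M))$ on $\{|\zeta-x|\le2\}$ is admissible.
\end{proof}

Lift a path in $\C^*$ to the universal cover of $\C^*$, where $\Hq$ becomes a line. The \emph{span} of the path is the combinatorial diameter of its intersection with this line. The path is \emph{generic} if its intersection with $\Hq$ has zero $\mu$-measure.

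\begin{definition}
Let $N(r)$ be the width of the family of chords of size at least $r$. Let $X(r)$ be the width of the family of generic paths of span at least $r$.
\end{definition}

Suppose a lifted path meets the line on both sides of a point $x$ but misses $x$. The times at which it meets the two half-lines form disjoint compact sets, so some chord of the path has $x$ in its shadow. Thus
\begin{equation}\label{eq:cover}
\begin{gathered}
\text{the shadows of the chords of a generic path of span at least $r$}\\
\text{cover $\mu$-almost all of an interval of combinatorial length $r$.}
\end{gathered}
\end{equation}
Let $\rho_m$ be admissible for chords of size at least $2^{-m}r$. The metric $\sum_{m\ge0}2^{1-m}\rho_m$ gives length at least $\min(1,\ell/r)$ to a chord of size $\ell$. By \eqref{eq:cover},
\begin{equation}\label{eq:XN}
X(r)^{1/2}\le\sum_{m\ge0}2^{1-m}N(2^{-m}r)^{1/2}.
\end{equation}

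\begin{lemma}\label{lem:free}
If there is no $Y$-critical point, the chords in $Y$ of size at least $r$ have width $O(1/r)$.
\end{lemma}

\begin{proof}
By reflection, $f$ induces an analytic diffeomorphism of $\R/\Z$. By Herman's theorem \cite{H79}, it is $C^1$-conjugate to the rotation, so $\omega(I)\asymp|I|$. Use the metric $|d\zeta|/(cr)$ on the strip of height $cr$ in $\UH/\Z$.
\end{proof}

\subsection{A quadratic bound}\label{ss:arcs}

Fix a nonempty finite set $\mathcal C\subset\Hq$ containing all critical points on $\Hq$. For a large integer $t$, put
\[
P_t=\{f^i(c):c\in\mathcal C,\ 1\le i\le t\}.
\]
Fix a side. Cut $\Hq$ into $O(t)$ arcs of combinatorial length at most $c/t$, with $P_t$ among the cut points. Take an arc of greatest harmonic length, and let $M_0$ be its closed middle half in the harmonic coordinate. Set $M_k=(M_0)_{-k}$ for $0\le k\le t$.

The arcs $M_1,\dots,M_t$ contain no critical points. If $c$ is small, \eqref{eq:bt} shows that for $1\le n\le t$ the arcs $M_0,\dots,M_n$ are $c/n$-separated, and that every arc of combinatorial length $C/n$ contains one of them. By Lemma \ref{lem:harmonic},
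\begin{equation}\label{eq:depth}
\omega(M_k)\ge ce^{-Ck}/t.
\end{equation}

For $t=\lceil C/r\rceil$, each chord of size at least $r$ covers some $M_k$. Chords that leave $A$ have width $O(1)$. Lemma \ref{lem:harmonic} and \eqref{eq:depth} therefore give
\begin{equation}\label{eq:quadratic}
N(r)=O(r^{-2}).
\end{equation}

\section{A covering estimate}\label{sec:covering}

\subsection{Tame paths}\label{ss:tame}

Let $S$ be the sphere punctured at $P_t\cup\{0,\infty\}$ and possibly at $O(t)$ further points. Its hyperbolic area is $O(t)$. Let $\pi:\tilde S\to S$ be the universal covering, and let $B(w,\lambda)$ denote an open hyperbolic ball in $\tilde S$.

For $j\le t$, the map $f^j$ is a covering over $S$. A \emph{sheet} of $f^j$ is a continuous map $\Psi:\tilde S\to\RS$ with $f^j\circ\Psi=\pi$. For each $w\in\tilde S$, the map $\Psi\mapsto\Psi(w)$ is a bijection from the sheets to $f^{-j}(\pi(w))$.

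Let $\sigma$ be a conformal metric of finite area on $S$. A \emph{counting function controlled by $\sigma$} is a function $n$ on balls of $\tilde S$ with the following properties. It is invariant under deck transformations, increasing under inclusion, and at most one on sufficiently small balls about any point. Moreover,
\begin{equation}\label{eq:control}
n(B(w,\lambda))\le C\Big(1+\int_{\partial B(w,\varrho)}\pi^*\sigma\Big)
\end{equation}
for $\lambda\le1$ and almost every $\varrho\in(\lambda,2\lambda)$.

Let $\sigma^*(w)$ be the supremum, over balls of radius at most two centered at $w$, of the mean density of $\pi^*\sigma$ relative to the hyperbolic metric. It descends to $S$, and
\begin{equation}\label{eq:maximal}
n(B(w,\lambda))\le C(1+\lambda\sigma^*(w)),\qquad
\int_S(\sigma^*)^2\,dA\le C\|\sigma\|^2 .
\end{equation}
The first inequality is the average of \eqref{eq:control} over $\varrho$. For the second, the Hardy--Littlewood inequality bounds $\int_{B(w,1)}(\sigma^*)^2$ by $C$ times the $\pi^*\sigma$-area of $B(w,3)$. Integrate this over $\pi(w)\in S$. By unfolding and the symmetry of distance, the two sides become constant multiples of $\int_S(\sigma^*)^2$ and $\|\sigma\|^2$.

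Let $s\ge s_0$, where $s_0$ is a large constant, and define
\[
\delta(w)=\sup\{\lambda\le1:n(B(w,\lambda))\le s\}.
\]
This is a positive $1$-Lipschitz function that descends to $S$. By \eqref{eq:maximal}, we have $1/\delta\le1+C\sigma^*/s$, so
\begin{equation}\label{eq:delta}
\int_S\delta^{-2}\,dA\le C\big(\|\sigma\|^2/s^2+t\big).
\end{equation}

Fix $j\le t$ and a set $E\subset f^{-j}(S)$ with $f^i(E)\subset A'$ for $0\le i\le j$. A path $\gamma$ through $z_0\in E$ is \emph{tame} at $z_0$ if
\begin{itemize}
\item $f^i(\gamma)$ has Euclidean length less than $\varepsilon$ for $0\le i\le j$, and
\item $f^j(\gamma)$ has hyperbolic length less than $\delta(f^j(z_0))/3$ in $S$.
\end{itemize}
The union $U$ of all tame paths is open, and its first $j$ iterates lie in $A$. Hence $f,\dots,f^j$ are holomorphic on $U$. Since $\delta$ is $1$-Lipschitz,
\begin{equation}\label{eq:near}
\Psi(w)\in U\quad\Longrightarrow\quad\Psi\big(B(w,\delta(w)/2)\big)\cap E\ne\emptyset .
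\end{equation}

\begin{lemma}\label{lem:tame}
The paths that fail to be tame at some point of $E$ lying on them have width at most
\begin{equation}\label{eq:tame}
C\int_U(f^j)^*(\delta^{-2}dA)+C\sum_{i=0}^j\int_U|(f^i)'|^2\,dx\,dy .
\end{equation}
If $f^j|_U$ is at most $m$-to-one, this is $O\big(m(\|\sigma\|^2/s^2+t)\big)$.
\end{lemma}

\begin{proof}
On $U$, take the maximum of the metrics $4(f^j)^*(ds/\delta)$ and $|(f^i)'||dz|/\varepsilon$ for $0\le i\le j$. Extend it by zero. Given a path that is not tame at $z_0$, grow a subpath from $z_0$ until one of the lengths first reaches its threshold. Until then, the subpath lies in $U$, and $\delta\le\frac43\delta(f^j(z_0))$ along its image. So the metric is admissible, which gives \eqref{eq:tame}.

For the last statement, note that each $f^i|_U$ is also at most $m$-to-one. Now use \eqref{eq:delta} and the finiteness of the area of $A$.
\end{proof}

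\subsection{Paths that meet the curve}\label{ss:curve}

In this subsection, $S=\C^*\setminus P_t$. Suppose $X(1/t)<\infty$. Let $\sigma$ be admissible for generic paths of span at least $1/t$, with $\|\sigma\|^2\le X(1/t)+1$.

For an open arc $I$, let $V_I$ be the union of $I$ and the two half-disks over $I$, one in the coordinate $p$ of each side. A \emph{bunch} is a component of $\pi^{-1}(V_I)$, where $|I|\le C_1/t$ and $C_1$ is a fixed large constant. Let $n(B)$ be the least number of bunches needed to cover $B\cap\pi^{-1}(\Hq)$.

\begin{lemma}\label{lem:bunch}
The function $n$ is a counting function controlled by $\sigma$. For each bunch and each $j\le t$, only $O(1)$ sheets of $f^j$ send a point of that bunch to $\Hq$.
\end{lemma}

\begin{proof}
All but countably many circles centered at $w$ project to generic paths, because $\pi^*\mu$ is locally finite. Cut such a circle, of $\sigma$-length $\Lambda$, into at most $\Lambda+1$ pieces of $\sigma$-length less than one. Each piece has span less than $1/t$.

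The components of $\Hq\setminus P_t$ have combinatorial length $O(1/t)$. Those meeting the shadows of a given piece therefore lie in a single arc $I$ with $|I|\le C_1/t$. The chords of the piece can be pushed into $V_I$ with their endpoints fixed. Hence all lifted components met by the piece lie in one bunch. Every lifted component tends to cusps at its ends, so if it meets a smaller concentric ball, it meets the circle. This proves \eqref{eq:control}. The other properties of $n$ are clear.

Let $V_i$ be the component of $f^{-i}(V_I)$ containing $I_{-i}$. A sheet as in the statement maps the bunch into $V_j$, so it suffices to bound the degree of $f^j:V_j\to V_I$.

Choose rays from the two poles to $\Hq\setminus(\overline I\cup P_t)$ that avoid $V_I$, and pull them back by branches along $\Hq$. Together with $\Hq\setminus I_{-i}$, they form a continuum disjoint from $V_i$. If $I_{-i}$ contains no critical value of $f$, this continuum contains all of them, and then $f:V_{i+1}\to V_i$ has degree one. By \eqref{eq:bt}, this is so for all but $O(1)$ values of $i<j$.
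\end{proof}

\begin{proposition}\label{prop:covering}
Let $s\ge s_0$. Outside a family of width $O(X(1/t)/s+st)$, every path $\gamma$ that meets $\Hq$ has the following properties.
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item For $0\le i\le t$, the path $f^i(\gamma)$ lies in $A'$ and has Euclidean length less than $\varepsilon$.
\item The path $f^t(\gamma)$ contains fewer than $s$ chords of size at least $1/t$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $j=t$ and $E=\Hq\cap f^{-t}(S)$. By \eqref{eq:near} and Lemma \ref{lem:bunch}, the map $f^t|_U$ is $O(s)$-to-one. Lemma \ref{lem:tame} bounds the width of the paths that are not tame, and tame paths satisfy (1). For the tame paths that violate (2), the metric $(f^t)^*\sigma/s$ on $U$ is admissible. Its area is $O(\|\sigma\|^2/s)$.
\end{proof}

\section{Paths with many chords}\label{sec:many}

Fix a side $Y$ for which there is a $Y$-critical point. Unless stated otherwise, chords in this section lie in $Y$. Let $a$ be a large integer and put
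\[
t=a^{40},\qquad u=a^{36},\qquad s=a^{20}.
\]
We use the arcs $M_0,\dots,M_t$ of \S\ref{ss:arcs}.

\begin{theorem}\label{thm:many}
Let $q\ge\sqrt t$. Consider the paths containing $q$ distinct chords that respectively cover $q$ distinct arcs $M_k$. Their width is $O(a^{78}\log a/q^2)$.
\end{theorem}

The series law and \eqref{eq:depth} alone give $O(a^{80}/q^2)$. The gain comes from the following observation. Many sheets can pull a single chord back to $\Hq$, but at most one sheet can do so for two chords in unrelated positions.

\subsection{Stopping times}

Call $M_0,\dots,M_u$ the \emph{terminal} arcs, and call the components of their complement in $\Hq$ the \emph{gaps}. Each gap has combinatorial length $\asymp1/u$ and contains $O(a^4)$ arcs $M_k$.

Suppose a chord $\gamma$ covers $M_k$. Lemma \ref{lem:trace} gives a \emph{chain} of successive traces $\gamma=\gamma^0,\gamma^1,\dots,\gamma^k$, where $\gamma^i$ covers $M_{k-i}$. The \emph{stopping time} of the chain is the least multiple $j\ge0$ of $u$ such that
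\begin{itemize}
\item $\gamma^j$ covers a terminal arc, or
\item $\gamma^i$ leaves $A'$ for some $i\le j$.
\end{itemize}
It is at most $k$. Let $\mathcal S(j)$ be the family of chords that have a chain, for some $k$, with stopping time at most $j$.

\begin{lemma}\label{lem:stop}
If $j\le t$ is a positive multiple of $u$, then $\mathcal S(j)$ has width $O(j^2)$. A semicircle in $\UH$ that encloses a lifted member of $\mathcal S(j)$ also belongs to $\mathcal S(j)$.
\end{lemma}

\begin{proof}
Cut $\Hq$ at the points of $\mathcal C_{-i}$ for $0\le i<j$. This gives $O(j)$ arcs $I$ of combinatorial length $O(1/j)$. Up to time $j$, each chain uses the branches along one of these arcs. Fix such an arc $I$.

Chords that leave $A'$ at time zero have width $O(1)$. If the chain first leaves $A'$ at a time $i\ge1$, then $\gamma^i$ has height at most one and diameter at least $h$ in $\UH$, and it passes over $f^i(I)$. These chords form a localized family. Summing over $i\le j$ gives width $O(j)$.

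Otherwise, the chain stays in $A'$ until it covers a terminal arc at one of $O(j/u)$ times $i$. It then covers one of the $O(1)$ terminal arcs within distance $C/u$ of $f^i(I)$. By Lemma \ref{lem:harmonic} and \eqref{eq:depth}, each choice contributes width $O(u)$. The total for $I$ is again $O(j)$. Summing over $I$ proves the first claim.

For the second claim, suppose a simple lifted chord $\beta^i$ separates $\gamma^i$ from $i\infty$. Its preimage under the lifted branch is a union of disjoint simple chords that separates $\gamma^{i+1}$ from $i\infty$. One of these chords already does so, and we call it $\beta^{i+1}$. Start with the semicircle as $\beta^0$. Each $\beta^i$ is at least as high as $\gamma^i$ and covers whatever $\gamma^i$ covers, so its chain stops no later.
\end{proof}

\subsection{Transversals}

Let $x_k\in\R/\Z$ be the harmonic midpoint of $M_k$. For $k>u$, put
\[
d_k=\min_{l<k}\dist(x_k,x_l),\qquad
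e_k=\{x_k+iy:\omega(M_k)/4\le y\le d_k\}.
\]
By the definition of $d_k$, the segments $e_k$ and their integer translates are uniformly separated in the hyperbolic metric of $\UH$. Choose pairwise disjoint hyperbolic neighborhoods $T_k$ of the $e_k$, of a fixed small radius. We regard $e_k$ and $T_k$ as subsets of $Y$ as well.

The \emph{index} of a chord is the least $k$ such that the chord covers $M_k$. Let $y_k$ be the infimum of the radii of half-disks centered at $x_k$ that contain a member of $\mathcal S(2u)$ covering $M_k$. Set
\[
e_k'=e_k\cap\{\im\zeta\ge y_k/4\}.
\]
If there is no such member, $e_k'$ is empty.

\begin{lemma}\label{lem:transversals}
The segments $e_k$ have total hyperbolic length $O(t^2)$, and the segments $e_k'$ have total hyperbolic length $O(u^2)$. For each $k>u$, outside a family of width $O(1)$, every lifted chord of index $k$ meets $e_k$, and it meets $e_k'$ if it belongs to $\mathcal S(2u)$.
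\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:depth}. By Lemma \ref{lem:stop}, the semicircles centered at $x_k$ with radius in $(y_k,d_k)$ belong to $\mathcal S(2u)$. Let $\rho$ be admissible for $\mathcal S(2u)$ on $\UH/\Z$. Apply the Cauchy--Schwarz inequality on each semicircle, using that $(\sin\vartheta)^{-1/2}$ is integrable. Integrating over the radius gives
\[
\log^+\frac{d_k}{y_k}\le C\int_{|\zeta-x_k|<d_k}\rho^2\Big(\frac{\im\zeta}{|\zeta-x_k|}\Big)^{1/2}.
\]
For given $\zeta$ and $D$, the points $x_k$ with $D\le|\zeta-x_k|<\min(2D,d_k)$ are $D$-separated, so there are $O(1)$ of them. Hence the weights on the right have bounded sum. It follows that the segments $e_k'$ have total length $O(\|\rho\|^2+t)$, and Lemma \ref{lem:stop} gives the second bound.

A chord of index $k$ meets the vertical line over $x_k$ at some height $y$. We discard three localized families.
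\begin{itemize}
\item If $y<\omega(M_k)/4$, the chord runs from distance $\omega(M_k)/4$ to distance $\omega(M_k)/2$ from $x_k$.
\item If $y>d_k$, the chord has diameter at least $d_k$. It also has an endpoint within $2d_k$ of $x_k$, because it covers no earlier arc.
\item If the chord is in $\mathcal S(2u)$ and $y<y_k/4$, it runs from distance $y_k/4$ to distance $y_k/2$ from $x_k$.
\end{itemize}
The remaining chords meet the required segments.
\end{proof}

\subsection{Counting sheets}

Let $S$ be $\C^*\setminus P_t$, further punctured at the endpoints of all $e_k$ and $e_k'$. A \emph{strand} is a component of some $\pi^{-1}(T_k)$. Its \emph{gap} is the gap containing $M_k$. Let $n(B)$ be the number of strands whose part over $e_k$ meets $B$. Define $n'(B)\le n(B)$ in the same way using $e_k'$.

The lifts of these segments run into cusps. So if one of them meets a ball, it meets every larger concentric circle. To pass from one strand to another, the circle must leave a definite hyperbolic neighborhood of the segment. Hence $n$ and $n'$ are counting functions, controlled by the restrictions $\sigma$ and $\sigma'$ of the hyperbolic metric of $\UH$ to such neighborhoods of the $e_k$ and the $e_k'$. By Lemma \ref{lem:transversals},
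\begin{equation}\label{eq:norms}
\|\sigma\|^2=O(t^2),\qquad\|\sigma'\|^2=O(u^2).
\end{equation}
We define $\delta$ as in \S\ref{ss:tame}, using $n$ and $s$.

Fix $j\le t$ and a strand $\tau$ over $T_k$. Let $M_l$ lie in the gap of $\tau$, with $l+j\le t$. Lift $M_l$ and $T_k$ over the same lift of that gap. The branch of $f^{-j}$ along $M_{l+j}$ then restricts to a section of $f^j$ over $T_k$. Exactly one sheet agrees with this section on $\tau$. We say that $M_l$ \emph{marks} this sheet at $\tau$.

Two gaps $I,I'$ are \emph{related} if $I=I'$, or if $I_{-i}$ and $I'_{-i}$ both contain critical points for some $i$. In the latter case, $\phi(I')$ meets a translate of $\phi(I)$ by an element of $\phi(\mathcal C)-\phi(\mathcal C)$. So each gap is related to $O(1)$ others. Two strands are related if their gaps are.

\begin{lemma}\label{lem:sheets}
\leavevmode
\begin{enumerate}[label=\textnormal{(\arabic*)}]
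\item Only $O(a^4)$ sheets of $f^j$ are marked at a given strand.
\item At most one sheet is marked at both of two unrelated strands.
\item If $j\ge a^{39}/2$, only $O(a)$ arcs mark a given sheet at a given strand.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) holds because a gap contains $O(a^4)$ arcs.

For (2), suppose distinct sheets $\Psi,\Psi'$ are both marked at strands with gaps $I,I'$. Let $i$ be least such that $f^{j-i}\circ\Psi\ne f^{j-i}\circ\Psi'$. These two maps differ everywhere, so the marking branches first separate at step $i$ on both strands. By Lemma \ref{lem:branches}, both $I_{-i}$ and $I'_{-i}$ contain critical points. Thus the strands are related.

For (3), suppose two arcs mark the same sheet at the same strand. By Lemma \ref{lem:branches}, the arc between them has $j$ consecutive preimages with no $Y$-critical point. By \eqref{eq:bt}, its combinatorial length is $O(1/j)$. The arcs $M_l$ are $c/t$-separated, so there are $O(t/j)=O(a)$ possibilities.
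\end{proof}

Let $E_j$ be the set of points $\Psi(w)$ whose iterates up to time $j$ lie in $A'$, where $w$ lies over some $e_k$ and $\Psi$ is marked at the strand of $w$. We say that a path is \emph{$j$-tame} if it meets $E_j$ and is tame at each point of $E_j$ on it.

By \eqref{eq:near} and Lemma \ref{lem:sheets}(1), the multiplicity in Lemma \ref{lem:tame} is $O(a^4s)$. So the paths that meet $E_j$ and are not $j$-tame have width
\begin{equation}\label{eq:wild}
O\big(a^4s(t^2/s^2+t)\big)=O(a^{64}).
\end{equation}

\subsection{Blocks}

A \emph{block} is a path containing $a^5$ chords that are not in $\mathcal S(a^{39})$ and that respectively cover distinct arcs $M_k$.

\begin{lemma}\label{lem:blocks}
The family of blocks has width $O(a^{68}\log a)$.
\end{lemma}

\begin{proof}
Choose a chain for each of the $a^5$ chords of a block. Below, $j$ ranges over the $O(a^4)$ multiples of $u$ in $[0,t]$.

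\smallskip
\noindent\textbf{Step 1: exceptional blocks.}
We discard a block in each of the following cases.
\begin{enumerate}[label=(\roman*)]
\item At some time $j$ before one of its chains stops, the trace belongs to an exceptional family of Lemma \ref{lem:transversals}. There are $O(t)$ indices, $O(a^4)$ branches for each index, and $O(a^4)$ times. The width is $O(a^{48})$.
\item For some $j$, it meets $E_j$ and is not $j$-tame. By \eqref{eq:wild}, the width is $O(a^{68})$.
\item One of its chains covers a terminal arc at a time $j$, and the iterates of the block stay in $A'$ up to time $j+u$.
\end{enumerate}
To estimate (iii), suppose the chain starts over $M_k$. Either $M_{k-j}$ is terminal, or the trace at time $j$ covers one of the two terminal arcs bounding the gap of $M_{k-j}$. Continue taking traces along this terminal arc. After at most $u$ steps, we reach a chord in $A'$ covering $M_0$. There are $O(ta^4)$ possible compositions of branches. By Lemma \ref{lem:harmonic} and \eqref{eq:depth}, each contributes width $O(\log t)$. So (iii) has width $O(a^{44}\log a)$.

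\smallskip
\noindent\textbf{Step 2: the chains stop at nearly the same time.}
Let $\gamma$ be a remaining block, and let $T>a^{39}$ be the largest of its stopping times. Consider a chain that stops at $T$. Up to time $T-u$ it stays in $A'$, and its trace at that time has index greater than $u$. By (i), the block meets $E_{T-u}$, and by (ii) it is $(T-u)$-tame. Since $\gamma$ meets $\Hq$, all its iterates up to time $T-u$ lie in $A'$. By (iii), no chain stops before $T-u$.

Put $j=T-2u$, so that $j\ge a^{39}/2$. No chain has stopped by time $j$, and all the traces at time $j$ belong to $\mathcal S(2u)$. By (i), each of them meets a segment $e_k'$. By (ii), $\gamma$ is $j$-tame.

Lift $f^j(\gamma)$ to $\tilde S$, and let $\Psi$ be the sheet that maps this lift back to $\gamma$. For each of the $a^5$ traces, the arc it tracks marks $\Psi$ at the strand it crosses. By Lemma \ref{lem:sheets}(3), each strand arises $O(a)$ times. Each trace has a gap related to those of only $O(a^4)$ others. Hence $\Psi$ is marked at both members of at least $c_1a^8$ unrelated pairs of strands, for a constant $c_1>0$.

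\smallskip
\noindent\textbf{Step 3: an admissible metric.}
Fix $j$. Call a sheet \emph{rich} in a ball $B$ if it is marked at both members of at least $c_1a^8$ unrelated pairs among the strands counted by $n'(B)$. By Lemma \ref{lem:sheets}(2), there are $O(n'(B)^2/a^8)$ rich sheets. There are none unless $n'(B)\ge ca^4$.

For dyadic $\lambda\le1$, let $Z_\lambda$ be the open set of points $\Psi(w)$ such that $\Psi$ is rich in $B(w,\min(\lambda,\delta(w)/2))$. Let $b(w)=(\sigma')^*(w)$. By \eqref{eq:maximal} and the definition of $\delta$, the multiplicity of $f^j|_{Z_\lambda}$ over $\pi(w)$ is
\[
O\big(\min(\lambda b(w),s)^2/a^8\big),
\]
and it vanishes unless $\lambda b(w)\ge1$.

On the open set of points whose first $j$ iterates lie in $A$, define a metric by
\[
\rho^2=4\sum_\lambda\lambda^{-2}\,\mathbf 1_{Z_\lambda}\,(f^j)^*ds^2 .
\]
Suppose Step 2 assigns the time $j$ to a block $\gamma$, and let $\ell$ be the hyperbolic length of $f^j(\gamma)$. By tameness, $\ell<\delta/2$ at every point of $f^j(\gamma)$. Thus $\gamma\subset Z_\lambda$ for the dyadic $\lambda\in(\ell,2\ell]$, and $\gamma$ has $\rho$-length at least one.

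There are $O(\log a)$ dyadic values with $1\le\lambda b\le s$, and the terms with $\lambda b>s$ decrease geometrically. By \eqref{eq:maximal} and \eqref{eq:norms},
\[
\|\rho\|^2\le\frac{C\log a}{a^8}\int_Sb^2\,dA=O(a^{64}\log a).
\]
Summing over $j$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:many}]
Consider first the paths for which at least $q/2$ of the chords belong to $\mathcal S(a^{39})$. By Lemma \ref{lem:stop} and the series law, their width is $O(a^{78}/q^2)$. Every other path contains at least $q/(4a^5)$ non-overlapping blocks. Apply Lemma \ref{lem:blocks} and the series law.
\end{proof}

\begin{corollary}\label{cor:polynomial}
As $r\to0$, we have $X(r)=O(r^{-2}\log^5(1/r))$.
\end{corollary}

\begin{proof}
Sort the chords of a generic path of span at least $r$ by side and by size. Class $0$ consists of sizes at least one, and class $m\ge1$ consists of sizes in $[2^{-m},2^{1-m})$. By \eqref{eq:cover}, on some side the shadows of some class $m$ cover measure at least $cr/(m+1)^2$ within an interval of combinatorial length $r$. So that class contains at least
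\[
q_m=\big\lceil cr2^m/(m+1)^2\big\rceil
\]
chords with disjoint shadows meeting that interval. By \eqref{eq:quadratic} and the series law, such paths have width $O((m+1)^4r^{-2})$. The sum over $2^m\le r^{-4}$ has the required order.

For $2^m>r^{-4}$, choose the least $a$ with $t=a^{40}\ge C2^m$. Then the chords cover distinct arcs $M_k$, and $q_m\ge\sqrt t$. Theorem \ref{thm:many} improves the bound to $O(m^5r^{-2}2^{-m/20})$. On a side $Y$ with no $Y$-critical point, the same bound follows from Lemma \ref{lem:free} and the series law. These terms sum to $O(r^{-2})$.
\end{proof}

\section{A priori bounds}\label{sec:bounds}

\subsection{Improving the exponent}

\begin{lemma}\label{lem:threehalves}
As $r\to0$, we have $N(r)=O(r^{-3/2}\log^5(1/r))$.
\end{lemma}

\begin{proof}
Take $t=\lceil C/r\rceil$, so that each chord of size at least $r$ covers one of the arcs $M_k$ for its side. Apply Proposition \ref{prop:covering} with $s=\sqrt t$. By Corollary \ref{cor:polynomial}, the exceptional family has width $O(t^{3/2}\log^5t)$.

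For any other chord covering $M_k$, a chain of traces stays in $A'$ and ends with a chord covering $M_0$. By Lemma \ref{lem:harmonic} and \eqref{eq:depth}, these chords have width $O(\log t)$ for each $k\le t$.
\end{proof}

The next lemma uses the fact that the image of a chord splits into more than linearly many chords of comparable size.

\begin{lemma}\label{lem:split}
There is a constant $C$ with the following property. For each large integer $K$, there is $C_K$ such that for all small $r$,
\[
N(r)\le\frac{C_K}{r}+\frac{C}{K^2}X(1/t),\qquad t=\lceil CK/r\rceil .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:free}, we need only consider a side $Y$ with a $Y$-critical point. Discard the exceptional family of Proposition \ref{prop:covering} for $s=K^2$. Partition $\Hq$ into $O(1/r)$ arcs $M$ with $r/3\le|M|\le r/2$. It suffices to show that the remaining chords covering a given $M$ have width at most $C_K$. We use two operations on a chord covering an arc $J$.

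\smallskip
\noindent\textbf{Continuation.}
If $J$ has no critical point in its interior, take a trace along $J$. Otherwise, the critical points cut $J$ into $O(1)$ pieces. Take a trace along the piece $J'$ whose image has the greatest harmonic length. A chord that covers $f(J')$ but not $f(J)$ has an endpoint in $f(J)$, and its diameter in $\UH$ is at least $c\,\omega(f(J))$. These chords form a localized family. So outside a family of width $O(1)$, the trace covers all of $f(J)$.

\smallskip
\noindent\textbf{Splitting.}
Suppose a $Y$-critical point lies in the combinatorial middle third of $J$. It cuts $J$ into two arcs. Let $J''$ be the one that does not contain $J'$. Continue the chord once with the arc $J$ and once with $J''$. Outside a family of width $O(1)$, this gives traces covering $f(J)$ and $f(J'')$, where $|J''|\ge|J|/3$.

The two traces come from different subpaths. Indeed, their branches differ everywhere by Lemma \ref{lem:branches}. If the subpaths were equal, the lifted traces would differ by a nonzero integer translation. Their shadows overlap, so they would have size at least one. This is excluded by Proposition \ref{prop:covering}(1).

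\smallskip
Now continue the original chord, starting with $J=M$, and split it at the first $K$ opportunities. Continue each of the $K$ new chords, and split it at its own first $K$ opportunities. By \eqref{eq:bt}, all this happens by time $t$. Continue all the chords up to time $t$.

The arcs and branches used depend only on $M$. An exceptional family occurs only when one of the $O(K^2)$ arcs contains a critical point, which happens $O(K)$ times for each arc. The exceptions therefore have total width at most $C_K$. Any other chord would have a $t$th image containing $K^2$ chords of size at least $r/27\ge1/t$. This contradicts Proposition \ref{prop:covering}(2).
\end{proof}

\begin{theorem}\label{thm:linear}
As $r\to0$, both $N(r)$ and $X(r)$ are $O(1/r)$.
\end{theorem}

\begin{proof}
Put $\kappa=8/5$. By Lemma \ref{lem:threehalves}, the function $r^\kappa N(r)$ is bounded near zero. Given a small $r_0$, choose $r\le r_0$ at which it is at least half its supremum over $(0,r_0]$. Then
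\[
N(r')\le2(r/r')^\kappa N(r)\qquad\text{for }r'\le r.
\]
Since $\kappa<2$, inequality \eqref{eq:XN} gives $X(1/t)\le CK^\kappa N(r)$ for the value of $t$ in Lemma \ref{lem:split}. Therefore
\[
N(r)\le C_K/r+CK^{\kappa-2}N(r).
\]
Fix $K$ with $CK^{\kappa-2}\le1/2$. Then $rN(r)\le2C_K$. By the choice of $r$, and since $\kappa>1$, we obtain $r_0N(r_0)\le2rN(r)\le4C_K$. This bounds $N$, and the bound for $X$ follows from \eqref{eq:XN}.
\end{proof}

\subsection{Localization}

Theorem \ref{thm:linear} controls the geometry on average over the curve. Averaging along an orbit turns it into a bound at each place.

\begin{proposition}\label{prop:separation}
Let $I\subset\Hq$ be a closed arc with $|I|=r>0$ small. Let $I^*$ be the arc of points at combinatorial distance at least $r$ from $I$. Then
\[
\diam I\le C\dist(I,I^*)
\]
in the Euclidean metric.
\end{proposition}

\begin{proof}
Let $x\in I$ realize the distance to $I^*$. Let $\Gamma$ be the family of circles centered at $x$ with radii between $\dist(I,I^*)$ and $\frac12\min(\diam I,\diam I^*)$. Each of them meets both arcs. Since $\diam I^*\ge c$, it suffices to show that $\Gamma$ has width $O(1)$.

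Put $t=\lceil1/r\rceil$, and use the setting of \S\ref{ss:curve} with $s=s_0$. By Theorem \ref{thm:linear}, we have $\|\sigma\|^2=O(t)$. The measures $(f^j)^*\mu$ are finite. After omitting countably many circles, we may therefore assume that $\mu(f^j(\gamma)\cap\Hq)=0$ for all $\gamma\in\Gamma$ and all $j$.

For $1\le j\le t$, let $U_j$ be the union of the tame paths for $E=I\cap f^{-j}(S)$. The $j$th image of a tame circle is generic and has span at least $r$, so its $\sigma$-length is at least one. Together with Lemma \ref{lem:tame}, this bounds the width of $\Gamma$ by
\begin{equation}\label{eq:local}
C\int_{U_j}(f^j)^*\big(\sigma^2+\delta^{-2}dA\big)+C\sum_{i=0}^j\int_{U_j}|(f^i)'|^2\,dx\,dy
\end{equation}
for each $j$.

We claim that for each $w\in S$, there are only $O(1)$ pairs $(j,z)$ with $z\in U_j$ and $f^j(z)=w$. Indeed, the lift of $\Hq$ in the ball of \eqref{eq:near} is covered by at most $s_0$ bunches. By \eqref{eq:bt}, the arc of each bunch meets $f^j(I)$ for $O(1)$ values of $j\le t$. For each such $j$, Lemma \ref{lem:bunch} allows $O(1)$ sheets.

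Now sum \eqref{eq:local} over $j$. By the claim and \eqref{eq:delta}, the first terms add up to $O(t)$. Group the second terms by $k=j-i$. For a fixed $k$, a point $w'\in A$ equals $f^{j-k}(z)$ for $O(1)$ pairs $(j,z)$, by the claim applied to $f^k(w')$. Each $k$ thus contributes $O(1)$. The whole sum is $O(t)$, so \eqref{eq:local} is $O(1)$ for some $j$.
\end{proof}

\section{Regularity and rigidity}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $I_1,I_2,I_3$ be consecutive arcs of the same small positive combinatorial length, and let $x,y$ be the endpoints of $I_2$. Since $I_3\subset I_1^*$, Proposition \ref{prop:separation} gives
\[
\diam I_1\le C|x-y|\le C\diam I_2 .
\]
The same argument with the orientation reversed gives $\diam I_2\le C\diam I_1$. Hence
\begin{equation}\label{eq:qs}
\diam I_1\asymp\diam I_2\asymp|x-y|.
\end{equation}

Suppose some fiber of $\phi$ is a nontrivial arc. Let $I_2$ consist of this fiber and a short arc on its right, and let $I_1$ lie on its left. As their common combinatorial length tends to zero, $\diam I_1\to0$ while $\diam I_2$ stays bounded below. This contradicts \eqref{eq:qs}. Thus $\phi$ is a conjugacy.

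By \eqref{eq:qs}, the curve $\Hq$ has bounded turning, so it is a quasicircle by Ahlfors' criterion \cite{A63}. Moreover, \eqref{eq:qs} and compactness show that $|x-x'|\le C|x-y|$ whenever $x'$ is combinatorially no farther from $x$ than $y$ is. So $\phi^{-1}$ is weakly quasisymmetric. For an embedding of the circle in the plane, this implies quasisymmetry \cite{TV80}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:rigidity} and \ref{thm:rational}]
By Theorem \ref{thm:main}, applied to an iterate where necessary, all the curves in the two statements are quasicircles. Under this additional hypothesis, Theorem \ref{thm:rigidity} is the $C^{1+\alpha}$ rigidity theorem of \cite[\S1.3]{Lim}, together with its corollaries on smoothness and on universality of dimension. The dimension is less than two because the curves are quasicircles. Under the same hypothesis, Theorem \ref{thm:rational}(1) is the theorem on J-rotational maps in \cite[\S1.1]{Lim}, and Theorem \ref{thm:rational}(2) is the combinatorial rigidity theorem and its corollary in \cite[\S1.2]{Lim}.
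\end{proof}

\begin{thebibliography}{dFdM00}

\bibitem[Ahl63]{A63}
L.~V. Ahlfors, \emph{Quasiconformal reflections}, Acta Math. \textbf{109} (1963), 291--301.

\bibitem[dFdM00]{dFdM}
E.~de Faria and W.~de Melo, \emph{Rigidity of critical circle mappings II}, J. Amer. Math. Soc. \textbf{13} (2000), 343--370.

\bibitem[DL22]{DL22}
D.~Dudko and M.~Lyubich, \emph{Uniform a priori bounds for neutral renormalization}, arXiv:2210.09280.

\bibitem[DLZ26]{DLZ26}
D.~Dudko, Y.~Luo and R.~Zhang, \emph{Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials}, arXiv:2610.37468.

\bibitem[Her79]{H79}
M.~R. Herman, \emph{Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES \textbf{49} (1979), 5--233.

\bibitem[KL09]{KL09}
J.~Kahn and M.~Lyubich, \emph{The Quasi-Additivity Law in conformal geometry}, Ann. of Math. \textbf{169} (2009), 561--593.

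\bibitem[Lim23a]{Lim23}
W.~R. Lim, \emph{A priori bounds and degeneration of Herman rings with bounded type rotation number}, arXiv:2302.07794.

\bibitem[Lim23b]{Lim}
W.~R. Lim, \emph{Rigidity of J-rotational rational maps and critical quasicircle maps}, arXiv:2308.07217.

\bibitem[Lim24]{Lim24}
W.~R. Lim, \emph{Hyperbolicity of renormalization of critical quasicircle maps}, arXiv:2405.09008.

\bibitem[Pet04]{Pe04}
C.~L. Petersen, \emph{On holomorphic critical quasi-circle maps}, Ergodic Theory Dynam. Systems \textbf{24} (2004), 1739--1751.

\bibitem[PZ04]{PZ04}
C.~L. Petersen and S.~Zakeri, \emph{On the Julia set of a typical quadratic polynomial with a Siegel disk}, Ann. of Math. \textbf{159} (2004), 1--52.

\bibitem[TV80]{TV80}
P.~Tukia and J.~V\"ais\"al\"a, \emph{Quasisymmetric embeddings of metric spaces}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{5} (1980), 97--114.

\bibitem[Zha11]{Z11}
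G.~Zhang, \emph{All bounded type Siegel disks of rational maps are quasi-disks}, Invent. Math. \textbf{185} (2011), 421--466.

\end{thebibliography}

\end{document}
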